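\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\mA}{\mathcal A}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mV}{\mathcal V}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal H\!om}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\At}{\mathrm{At}}
\newcommand{\at}{\mathrm{at}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

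\title{Centers of two-dimensional Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Noether's formula for an indecomposable two-dimensional Calabi--Yau
category that has one smooth compact moduli space of stable objects of
positive dimension. We deduce that its Hochschild cohomology is that of a K3
surface or an abelian surface. The moduli space has the cohomology ring and
the Chern numbers of a moduli space of sheaves on such a surface. We give
applications to categories with a stability condition and to inner products of
symplectic 2-representations.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

Let $\varrho$ be a 2-representation of a finite group $G$ on a linear category
$\mV$. Ganter \cite{Ga} identified the center of the equivariant category
$\mV^G$, as an algebra, in terms of the categorical traces of \cite{GK}. For a
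smooth and proper dg category the center is Hochschild cohomology, and her
theorem reads
\begin{equation}\label{eq:ganter}
 \HH^\bullet(\mV^G)\cong\Big(\bigoplus_{g\in G}\mathbb Tr^\bullet(\varrho(g))\Big)^G
\end{equation}
(see also \cite{Pe1}). Write $\chi(\mC)=\sum(-1)^i\dim\HH^i(\mC)$. Then
\begin{equation}\label{eq:inner}
 \chi(\mV^G)=\frac1{|G|}\sum_{gh=hg}\chi_\varrho(g,h),
\end{equation}
where the \emph{2-character} $\chi_\varrho(g,h)$ is the supertrace of $h$ on
$\mathbb Tr^\bullet(\varrho(g))$. This is the inner product of $\varrho$ with the
trivial 2-representation. For an action on a variety it is the orbifold Euler
number \cite{HH}.

If $G$ acts faithfully and symplectically on a K3 or abelian surface, then
\eqref{eq:inner} equals $24$ or $0$. The reason is geometric: the minimal
resolution of the quotient is again a K3 or abelian surface. If $G$ acts only
on the derived category, there is no quotient to resolve. What remains is that
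$\mV^G$ is a \emph{CY2 category}, that is, a smooth and proper dg category
whose Serre functor is the shift $[2]$. One is led to the following question.

\begin{quote}
Does every indecomposable CY2 category have the center of a K3 surface or of
an abelian surface?
\end{quote}

The question matters well beyond group actions. Moduli spaces of stable
objects in CY2 categories are holomorphic symplectic \cite{Mu1,KM,Pe2}, so a
category with a different center would be a natural source of new hyperk\"ahler
manifolds. In the literature, the size of the center is computed example by
example \cite{Ku} or made part of the definition of a noncommutative K3 surface
\cite{MS}. The moduli spaces are then identified by deforming the category to
an actual surface \cite{BLMNPS,PPZ}. To our knowledge, no bound on the
dimension of the center was known, even in the presence of such moduli spaces.

We answer the question for all CY2 categories that have a moduli space in the
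following sense.

\begin{Def}\label{def:moduli}
A \emph{compact moduli space} for a CY2 category $\mC$ is a connected, smooth,
proper algebraic space $M$ of positive dimension, with a possibly twisted
family $\EE=\{E_x\}_{x\in M}$ of objects of $\mC$, such that
\begin{enumerate}
\item $\Ext^{<0}(E_x,E_y)=0$ for all $x,y$, and $\Hom(E_x,E_y)$ is $\CC$ for
 $x=y$ and zero otherwise;
\item the Kodaira--Spencer maps $T_xM\to\Ext^1(E_x,E_x)$ are isomorphisms.
\end{enumerate}
\end{Def}

Serre duality makes $\Ext^1(E_x,E_x)$ symplectic, so $\dim M=2n$ is even.

\begin{Thm}\label{thm:center}
Let $\mC$ be an indecomposable CY2 category over $\CC$ that has a compact
moduli space. Then the graded algebra $\HH^\bullet(\mC)$ is isomorphic to the
Hochschild cohomology of a K3 surface or of an abelian surface. In particular,
its dimensions in degrees $0,\dots,4$ are
\[
 (1,0,22,0,1)\quad\text{or}\quad(1,4,6,4,1).
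\]
\end{Thm}

We do not assume that $\mC$ deforms to a surface, or even that it embeds in the
derived category of a variety. The main step is the identity
\begin{equation}\label{eq:noether}
 \chi(\mC)=24-6\dim\HH^1(\mC).
\end{equation}
For a surface with trivial canonical bundle this is Noether's formula
$c_2=12\chi(\mO)$. The same method determines the cohomology of the moduli
space.

\begin{Thm}\label{thm:moduli}
In the situation of Theorem \ref{thm:center}, let $M$ be a compact moduli space
of dimension $2n$. In the first case put $M'=S^{[n]}$, the Hilbert scheme of a
K3 surface $S$. In the second case put $M'=S^{[n-1]}\times\widehat S$ for an
abelian surface $S$. Then there is an isomorphism of algebras
\[
 H^\bullet(M,\CC)\cong H^\bullet(M',\CC)
\]
that preserves the Hodge bigrading, the Chern classes and the integral.
\end{Thm}

So smooth compact moduli spaces of stable objects in CY2 categories never have
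new Hodge numbers or new Chern numbers. Two things are not proved here. We say
nothing about CY2 categories without a compact moduli space, and we do not
show that $M$ is a deformation of $M'$.

Here is an outline. Section \ref{sec:traces} sets up traces and the Cardy
condition for a family of objects. In Section \ref{sec:taut} we use the Atiyah
class to map the center of $\mC$ to the cohomology of $M$. Section
\ref{sec:poisson} is the core of the paper. There we compute the contraction
$\Lambda$ with the Poisson bivector of $M$ on the resulting classes. The answer
depends only on the product in the center. Hodge theory provides a conjugate
operator $\bar\Lambda$ that commutes with $\Lambda$. Evaluating
$[\Lambda,\bar\Lambda]=0$ on one class of degree six gives \eqref{eq:noether}.

Section \ref{sec:appl} contains applications. The hypothesis of Theorem
\ref{thm:center} holds for every admissible CY2 subcategory of the derived
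category of a smooth projective variety that carries a stability condition
with proper moduli spaces. It also holds for the equivariant categories of
faithful symplectic 2-representations on K3 and abelian surfaces that fix a
stability condition in Bridgeland's component. For these, \eqref{eq:inner} is
therefore $0$ or $24$, as the physics of sigma models predicts \cite{GV}.

Several ingredients come from earlier work. The Cardy condition for categories
is due to C\u{a}ld\u{a}raru and Willerton \cite{CW}. Forms on moduli spaces
were built from Atiyah classes by Kuznetsov and Markushevich \cite{KM}. The
formula for the diagonal of $M$ is Markman's \cite{Ma}. Contracting Atiyah
classes with a Poisson bivector is the mechanism of Rozansky--Witten theory
\cite{Ka}, and our rules for doing so parallel the $\mathfrak{gl}_N$ weight
system \cite{BN}. The two commuting copies of $\mathfrak{sl}_2$ are familiar
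from Verbitsky's work \cite{Ve}. For sheaves on K3 surfaces, the universality
of tautological integrals was proved by Oberdieck \cite{Ob} using monodromy.
The way in which a commutator produces the number $24$ recalls the light-cone
derivation of the critical dimension of the bosonic string \cite{GGRT}.

\subsection{Notation}

We work over $\CC$. Categories are pretriangulated and idempotent complete,
functors are derived, and the Koszul sign rule is in force. A smooth and proper
category is \emph{indecomposable} if it is nonzero and is not a product of two
nonzero categories. Equivalently, $\HH^0$ is a local ring.

A family of objects over $Y$ is an object of
$\mC_Y=\mC\otimes\operatorname{Perf}(Y)$. A twisted family over $M$ is a family
over a $\mu_r$-gerbe on $M$. The gerbe has the same Hodge and rational
cohomology as $M$, and we omit it from the notation.

A smooth proper algebraic space is Moishezon, so it satisfies the
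$\partial\bar\partial$-lemma \cite{DGMS}. Hence
\[
 H:=H^\bullet(M,\CC)=\bigoplus H^{p,q},\qquad H^{p,q}=H^q(M,\Omega^p),
\]
as algebras, and complex conjugation exchanges $H^{p,q}$ and $H^{q,p}$. We
scale Atiyah classes so that $\ch=\str\exp(\At)$. Chern characters of perfect
complexes are rational. One may check this on a smooth projective variety that
maps onto the gerbe and is generically finite over it.

\section{Traces in families of objects}\label{sec:traces}

\subsection{Background and definitions}

Let $\mC$ be a CY2 category. Fix an isomorphism between its Serre bimodule and
$[2]$. This amounts to a linear form of degree $-2$ on Hochschild homology that
induces perfect pairings on morphism spaces. For a family $F$ over a smooth
base $Y$, put $\mA=\sHom(F,F)$. This is an algebra in the derived category of
$Y$. Base change gives a graded cyclic trace
\[
 \tr:\mA\to\mO_Y[-2],
\]
and the pairing $\tr(fg)$ is perfect. Its \emph{copairing} is the graded
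symmetric class
\[
 \kappa=\kappa'\otimes\kappa''\in H^2(Y,\mA\otimes\mA)
 \quad\text{with}\quad \tr(f\kappa')\,\kappa''=f.
\]
Formulas written with elements stand for identities between morphisms in the
derived category. They remain valid after tensoring with the graded commutative
algebra $\Omega=\bigoplus_p\Omega^p_Y[-p]$.

The category $\mC\otimes\mC^{\mathrm{op}}$ carries the product trace, of degree
$-4$. Since $\mC$ is smooth, it contains the diagonal bimodule $\mathbf 1$. So
the center
\[
 A=\HH^\bullet(\mC)=\Ext^\bullet(\mathbf 1,\mathbf 1)
\]
is a finite dimensional, graded commutative Frobenius algebra. We write
$\la\ \ra:A^4\to\CC$ for its trace and $\sum e_\mu\otimes e^\mu$ for its
copairing, with the $e_\mu$ homogeneous. Then
\begin{equation}\label{eq:euler}
 \sum_{|e_\mu|=i}\la e_\mu e^\mu\ra=(-1)^i\dim A^i.
\end{equation}
The center acts on $F$ by a central algebra map $\iota:A\otimes\mO_Y\to\mA$.
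Inside $\tr$ we write $a$ for $\iota(a)$.

\subsection{The Cardy condition}

We need the following relative version of a result of \cite{CW}.

\begin{Lem}\label{lem:cardy}
There is a map $\iota^*:\mA\to A\otimes\mO_Y[2]$ such that
\[
 \la a\,\iota^*(f)\ra=\tr(af)\quad\text{and}\quad
 \iota\iota^*(f)=\kappa'f\kappa''.
\]
\end{Lem}

\begin{proof}
Let $Q=F\boxtimes F^{\mathrm{op}}$ be the family of bimodules that represents
$\sHom(F,-)\otimes F$. Its endomorphism algebra is
$\mA\otimes\mA^{\mathrm{op}}$, with trace $\tr\otimes\tr$. Let
$\epsilon:Q\to\mathbf 1$ be the evaluation map. By adjunction,
$f\mapsto\epsilon(f\otimes1)$ identifies $\mA$ with $\sHom(Q,\mathbf 1)$. Under
this identification, $a\epsilon$ corresponds to $\iota(a)$, and
$\epsilon(f\otimes g)$ corresponds to $(-1)^{|f||g|}gf$.

By Serre duality there is a map $\eta:\mathbf 1\to Q[2]$ with
$\la\epsilon(f\otimes1)\eta\ra=\tr f$. Put
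$\iota^*(f)=\epsilon(f\otimes1)\eta$. This gives the first identity. By
cyclicity, the trace of $(f\otimes g)\eta\epsilon$ is $\tr(fg)$. Hence
$\eta\epsilon=\kappa$, and
\[
 \iota^*(f)\,\epsilon=\epsilon(f\otimes1)\kappa.
\]
Since $\kappa$ is graded symmetric, this is the second identity.
\end{proof}

The supertrace of an even endomorphism $\Phi$ of $\mA$ is
$\tr(\kappa'\Phi(\kappa''))$. So for even classes
$f,g\in H^\bullet(Y,\Omega\otimes\mA)$ we obtain
\begin{equation}\label{eq:cardy}
 \str(x\mapsto fxg)=\la\iota^*(f)\,\iota^*(g)\ra
 =\sum_\mu\tr(e_\mu f)\tr(e^\mu g).
\end{equation}

\subsection{Examples}

\subsubsection{Sheaves on surfaces}\label{sec:sheaves}

For a projective K3 surface $S$, ideal sheaves make $S^{[n]}$ a compact moduli
space for $D^b(S)$. For an abelian surface $S$, the sheaves $I_Z\otimes L$ with
$L\in\widehat S$ do the same for $S^{[n-1]}\times\widehat S$. See \cite{Mu1}.

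\subsubsection{Moduli spaces of dimension two}\label{sec:surfaces}

Let $\mC$ be indecomposable, with a compact moduli space $M$. On $M\times M$ we
have the complex
\[
 \mE=\sHom(p_2^*\EE,p_1^*\EE).
\]
For $n=1$, both theorems follow from a standard argument, which we recall. In
this case $M$ is a K3 or abelian surface. The family defines a functor $\Phi$
from a twisted derived category $D^b(M,\alpha)$ to $\mC$. Let $\Phi^R$ be its
right adjoint. The kernel of $\Phi^R\Phi$ is $\mE[2]$, which is a line bundle
on the diagonal by Lemma \ref{lem:local}. The unit of the adjunction vanishes
nowhere, because $\Phi(\mO_x)\neq0$. Hence $\Phi$ is fully faithful.

As the Serre functor is a shift, the image of $\Phi$ is a direct factor of
$\mC$. So $\Phi$ is an equivalence. Finally, the torsion twist
$\alpha\boxtimes\alpha^{-1}$ is trivialized on the formal neighbourhood of the
diagonal. Therefore $\HH^\bullet(\mC)\cong\HH^\bullet(M)$ as algebras.

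\section{Tautological classes}\label{sec:taut}

In this section and the next, $\mC$ is indecomposable and $M$ is a compact
moduli space of dimension $2n\geq4$. We take $Y=M$ and $F=\EE$, and we put
\[
 s=\sum(-1)^i\dim\Ext^i(E_x,E_x)=2-2n\neq0.
\]

\subsection{Definitions}

The cohomology sheaves of $\mA$ are $\mO$, $T_M$ and $\mO$, in degrees $0$, $1$
and $2$. In particular, $\iota:A\to H^\bullet(M,\mA)$ kills $A^{<0}$ and the
maximal ideal $\mathfrak m$ of $A^0$. The local Frobenius algebra $A$ has a
one-dimensional socle. It is spanned by an element $\omega\in A^4$ with
$\la\omega\ra=1$.

Let $v\in A^2$ be the value of $\iota^*(1)$ at a point of $M$. Then
$\la av\ra=\tr(a)$ for $a\in A^2$, and $\la v^2\ra=s$ by \eqref{eq:cardy}. For
$a\in A^2$ the product $av$ pairs to zero with $\mathfrak m$, so
\begin{equation}\label{eq:av}
 av=\tr(a)\,\omega.
\end{equation}
Put $u=v/s$. Then $\tr(u)=1$ and $u^2=\omega/s$.

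Let $\At\in H^1(M,\Omega^1\otimes\mA)$ be the Atiyah class of $\EE$ along $M$.
We normalize it by setting
\[
 \ell=\tr(u\,\At)\in H^{1,1},\qquad \at=\At-\ell.
\]
This is an even element of $H^\bullet(M,\Omega\otimes\mA)$. Viewed as a map
$T_M[-1]\to\mA$, it induces the Kodaira--Spencer isomorphism up to a nonzero
scalar.

\begin{Def}
For $a\in A^i$ and $k\geq0$, the \emph{tautological class} $\tau_k(a)$ is
\[
 \tau_k(a)=\tr(a\,\at^k)\in H^{k,k+i-2}.
\]
We also put
\[
 t_k=\iota^*(\at^k)\in H\otimes A,\qquad
 \theta(a)=\sum_k\frac{\tau_k(a)}{k!},\qquad
 \theta^\vee(a)=\sum_k(-1)^k\frac{\tau_k(a)}{k!}.
\]
\end{Def}

Thus $\tau_k(a)=\la a\,t_k\ra$. We have $\tau_0(1)=\tau_1(1)=0$ for degree
reasons, and $\tau_1(u)=0$ by our normalization. Two classes play a special
role:
\[
 \sigma=\tau_2(1)\in H^{2,0},\qquad z=\tau_0(\omega)\in H^{0,2}.
\]
By Serre duality, $\sigma$ is a symplectic form.

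\begin{Lem}\label{lem:K}
The class
\[
 K=\sum_\mu\theta(e_\mu)\times\theta^\vee(e^\mu)\in H^\bullet(M\times M,\CC)
\]
has the following properties.
\begin{enumerate}
\item It is rational.
\item It restricts to $\theta(v)$ on $M\times\{x\}$, and to $2-\ch(T_M)$ on the
 diagonal $\Delta$.
\item The Chern classes that belong to the Chern character $-K$ satisfy
 $c_{2n-1}=0$ and $c_{2n}=[\Delta]$.
\item The K\"unneth components of $K$ generate the algebra $H$.
\end{enumerate}
\end{Lem}

\begin{proof}
The Atiyah class of $\mE$ is $x\mapsto(p_1^*\At)x-x(p_2^*\At)$. Apply
\eqref{eq:cardy} on $M\times M$ to $F=p_1^*\EE\oplus p_2^*\EE$, with
$f=\exp(p_1^*\At)\oplus0$ and $g=0\oplus\exp(-p_2^*\At)$. This gives
\[
 \ch(\mE)=K\cdot\exp(p_1^*\ell-p_2^*\ell).
\]
At a point, $\theta^\vee(a)$ restricts to $\la av\ra$. On the diagonal, $\mE$
restricts to $\mA$. This proves (2). In particular
$c_1(\mE|_{M\times\{x\}})=s\ell$, so $\ell$ is rational and (1) follows. Part
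(3) is Lemma \ref{lem:markman}. It implies (4), because the K\"unneth
components of $[\Delta]$ span $H$.
\end{proof}

For a holomorphic vector field $X$, let $i_X$ denote contraction with $X$. It
is an odd derivation.

\begin{Lem}\label{lem:D}
For $\alpha\in A^1$ there are unique $X_\alpha\in H^0(M,T_M)$ and
$\eta_\alpha\in H^{0,1}$ with $\iota(\alpha)=i_{X_\alpha}\at+\eta_\alpha$. The
operator $D_\alpha=i_{X_\alpha}+\eta_\alpha$ on $H$ satisfies
\[
 D_\alpha\theta(a)=\theta(\alpha a).
\]
Moreover, $i_{X_\alpha}\sigma=2\tau_1(\alpha)$.
\end{Lem}

\begin{proof}
The maps $1$ and $\at$ identify $\mO\oplus T_M[-1]$ with the truncation of
$\mA$ in degrees at most one. This gives the first claim. By cyclicity of the
trace,
\[
 i_{X_\alpha}\tau_k(a)=k\tr\big((\alpha-\eta_\alpha)\,a\,\at^{k-1}\big),
\]
and the other claims follow.
\end{proof}

\subsection{The center acts faithfully}

For subcategories of derived categories of varieties, the next statement would
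follow from Hodge symmetry. In general we deduce it from the formula for the
diagonal.

\begin{Prop}\label{prop:faithful}
The algebra $A$ is concentrated in degrees $0,\dots,4$, and $A^0=\CC$. There is
a number $\lambda\neq0$ with
\[
 \overline{\theta(1)}=\lambda\,\theta(\omega).
\]
In particular, $\bar\sigma=2\lambda z$ and $z^n\neq0$.
\end{Prop}

\begin{proof}
Since $\iota$ kills $A^{<0}$ and $\mathfrak m$, we have
\begin{equation}\label{eq:Ksplit}
 K=\theta(1)\times\theta^\vee(\omega)+\theta(\omega)\times\theta^\vee(1)
 +\sum_{1\leq|e_\mu|\leq3}\theta(e_\mu)\times\theta^\vee(e^\mu).
\end{equation}
Suppose that $\theta(\omega)=0$. Then Lemma \ref{lem:K}(4) shows that $\sigma$
is a polynomial in the holomorphic 1-forms $\tau_1(\alpha)$ with
$\alpha\in A^1$. As $\sigma^n\neq0$, some $2n$ of these forms have nonzero
product. This product vanishes nowhere, since the canonical bundle is trivial.
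By Lemma \ref{lem:D}, the corresponding vector fields $X_j=X_{\alpha_j}$
trivialize $T_M$.

Let $\xi_1,\dots,\xi_{2n}$ be the dual frame, and put
$m=\sum\xi_j\eta_{\alpha_j}\in H^{1,1}$. Then
$i_{X_j}\circ\exp(m)=\exp(m)\circ D_{\alpha_j}$. By \eqref{eq:av},
\[
 i_{X_j}i_{X_k}\big(\exp(m)\,\theta(v)\big)
 =\exp(m)\,\theta(\alpha_j\alpha_kv)=0
\]
for all $j$ and $k$. Now $H$ is the exterior algebra on the $\xi_j$ over
$H^{0,\bullet}$. It follows that $\exp(m)\theta(v)$ has no components of degree
greater than two, so it equals $s+sm$. The total Chern class of its negative is
$\exp(-sm)$. On the other hand, Lemma \ref{lem:markman}, restricted to
$M\times\{x\}$, says that the Chern class in degree $4n-2$ is zero and that the
one in degree $4n$ is not. So $m^{2n-1}=0$ and $m^{2n}\neq0$, a contradiction.

Therefore $\theta(\omega)\neq0$. The kernel of $\iota$ is an ideal that does
not contain the socle, so it is zero. Hence $A^{<0}=0$ and $\mathfrak m=0$. By
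duality, $A^{>4}=0$.

The first two terms of \eqref{eq:Ksplit} are the parts of $K$ whose first
factor has $p-q=2$ and $p-q=-2$, respectively. They are nonzero, and they are
conjugate to each other because $K$ is real. This gives $\lambda$.
\end{proof}

From now on we write $h^i=\dim A^i$ and $\chi=\chi(\mC)$. By duality,
$h^3=h^1$. We can now decompose
\[
 t_0=z+b+v\qquad\text{with }b\in H^{0,1}\otimes A^1.
\]
Put $\zeta=\la ub^2\ra\in H^{0,2}$. Expanding the powers of $t_0$, we find
\begin{equation}\label{eq:t0}
 \la t_0^2\ra=s,\qquad \la u\,t_0^2\ra=2z+\zeta,\qquad
 \la t_0^3\ra=3s(z+\zeta).
\end{equation}

\section{The Poisson contraction}\label{sec:poisson}

\subsection{Cutting and joining}

The map
\[
 (1,\at,u):\mO\oplus T_M[-1]\oplus\mO[-2]\longrightarrow\mA
\]
is an isomorphism, as one sees on cohomology sheaves. The middle summand is
orthogonal to the other two, because $\tau_1(1)=\tau_1(u)=0$. On the outer
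summands we have $\tr(1)=0$, $\tr(u)=1$ and $\tr(u^2)=z/s$. Hence
\begin{equation}\label{eq:kappa}
 \gamma:=\kappa-1\otimes u-u\otimes1+\frac zs\,(1\otimes1)
\end{equation}
is the copairing of the middle summand.

The pairing on that summand is a multiple of $\sigma$. So $\gamma$ is the image
of a multiple of the Poisson bivector $\sigma^{-1}$. Let $\Lambda$ be
contraction with this bivector, scaled so that
\[
 \Lambda(\at\otimes\at)=\gamma.
\]
It induces an $H^{0,\bullet}$-linear differential operator of second order,
\[
 \Lambda:H^{p,q}\to H^{p-2,q}.
\]
Write $\{x,y\}=\Lambda(xy)-\Lambda(x)y-x\Lambda(y)$ for the associated
biderivation.

\begin{Prop}\label{prop:cutjoin}
For homogeneous $a,a'\in A$ we have
\begin{align}
 \Lambda\tau_k(a)&=\frac k2\sum_{i+j=k-2}\la a\,t_it_j\ra
 -\binom k2\Big(2\tau_{k-2}(au)-\frac zs\,\tau_{k-2}(a)\Big),\label{eq:cut}\\
 \frac{\{\tau_{k+1}(a),\tau_{l+1}(a')\}}{(k+1)(l+1)}
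 &=\tau_{k+l}(aa')-\tau_k(au)\tau_l(a')-\tau_k(a)\tau_l(ua')\notag\\
 &\qquad+\frac zs\,\tau_k(a)\tau_l(a').\label{eq:join}
\end{align}
\end{Prop}

\begin{proof}
The class $\at$ is even and has form degree one. So $\Lambda$ acts on a product
of copies of $\at$ by summing over all pairs of factors, and replacing the
chosen pair by $\gamma$. We substitute \eqref{eq:kappa} for $\gamma$.

Consider a pair inside $\tr(a\,\at^k)$, with $i$ factors between its two
members. There are $k-1-i$ such pairs. Put $j=k-2-i$. By Lemma
\ref{lem:cardy}, the term $\kappa$ contributes
\[
 \tr(a\,\at^j\kappa'\,\at^i\kappa'')=\la a\,t_it_j\ra.
\]
The other terms of \eqref{eq:kappa} are central, and contribute
$-2\tau_{k-2}(au)+(z/s)\tau_{k-2}(a)$. Summing over all pairs and symmetrizing
in $i$ and $j$ gives \eqref{eq:cut}.

The bracket collects the $(k+1)(l+1)$ pairs with one member in each trace. For
these, $\kappa$ contributes
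\[
 \tr(a\,\at^k\kappa')\tr(\kappa''\at^l a')=\tau_{k+l}(aa').
\]
The other terms of \eqref{eq:kappa} give the rest of \eqref{eq:join}.
\end{proof}

For instance, $\Lambda\sigma=s-2=-2n$ and $\{\sigma,\sigma\}=4\sigma$. These
agree with the usual relation $[\Lambda,\sigma]=2(p-n)$ on $H^{p,q}$.

For an operator $T$ on $H$, let $\bar T(x)=\overline{T(\bar x)}$.

\begin{Lem}\label{lem:commute}
Let $T$ and $T'$ each be one of the following operators: $\Lambda$, a
contraction $i_X$, or multiplication by a holomorphic form. Then $T$ and
$\bar T'$ commute in the graded sense.
\end{Lem}

\begin{proof}
Since $\Lambda$ commutes with $H^{0,\bullet}$, its conjugate commutes with
$H^{\bullet,0}$. Up to scalars, $(\bar\sigma,\,q-n,\,\bar\Lambda)$ is an
$\mathfrak{sl}_2$-triple. It acts on the finite dimensional space
$\operatorname{End}(H)$. There $\Lambda$ has weight zero and is killed by the
raising operator. So it is also killed by the lowering operator, which means
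that $[\bar\Lambda,\Lambda]=0$. Finally, $i_X$ is a multiple of the commutator
of $\Lambda$ with multiplication by the 1-form $i_X\sigma$.
\end{proof}

\subsection{Noether's formula}

\begin{Thm}\label{thm:noether}
We have $\chi=24-6h^1$.
\end{Thm}

\begin{proof}
We compute the class
\[
 \Lambda\big(\overline{\Lambda\tau_4(1)}\big)\in H^{0,2}
\]
in two ways.

\smallskip\noindent\emph{First computation.}
By Proposition \ref{prop:faithful}, we have
$\overline{\tau_4(1)}=12\lambda\,\tau_2(\omega)$. Formula \eqref{eq:cut} gives
$\Lambda\tau_2(\omega)=(1+1/s)z^2$. Further, $\Lambda(\sigma^2)=2s\sigma$.
Conjugating this and using $\bar\sigma=2\lambda z$, we get
$\bar\Lambda(z^2)=sz/\lambda$. By Lemma \ref{lem:commute},
\begin{equation}\label{eq:first}
 \Lambda\big(\overline{\Lambda\tau_4(1)}\big)
 =\bar\Lambda\Lambda\big(\overline{\tau_4(1)}\big)=12(s+1)\,z.
\end{equation}

\smallskip\noindent\emph{Second computation.}
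Consider the following classes in $H^{2,2}$:
\[
 w=\tau_2(u),\qquad c=\la t_2t_0\ra-\la t_1^2\ra,\qquad
 P=\sum_{|e_\mu|=1}\tau_2(e_\mu)\tau_0(e^\mu).
\]
By Lemma \ref{lem:K}, the class $w$ is real, and so is
$c=-\ch_2(T_M)=c_2(M)$. The components of $K$ in $H^{2,0}\otimes H^{0,2}$ and
$H^{0,2}\otimes H^{2,0}$ are $\frac12\sigma\times z$ and
$\frac12z\times\sigma$. They are conjugate, so $\sigma z$ is real. In the same
way, the components in $H^{2,1}\otimes H^{0,1}$ and $H^{1,2}\otimes H^{1,0}$
are conjugate. Restricting them to the diagonal gives
\[
 \bar P=-2\sum_{|e_\mu|=3}\tau_1(e_\mu)\tau_1(e^\mu).
\]
Since $\la t_2t_0\ra=\sigma z+P+sw$, formula \eqref{eq:cut} yields
\begin{align}
 \Lambda\tau_4(1)
 &=4\la t_2t_0\ra+2\la t_1^2\ra-12w+\frac6s\,\sigma z\notag\\
 &=6\Big(1+\frac1s\Big)\sigma z+6(s-2)w-2c+6P.\label{eq:tau4}
\end{align}
We apply $\Lambda$ to the conjugate of each term. From \eqref{eq:cut} and
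\eqref{eq:t0},
\[
 \Lambda(\sigma z)=(s-2)z,\qquad \Lambda w=\Big(2-\frac1s\Big)z+\zeta.
\]
Expand $\la t_it_j\ra=\sum\tau_i(e_\mu)\tau_j(e^\mu)$. Then \eqref{eq:cut},
\eqref{eq:join} and \eqref{eq:euler} give
\[
 \Lambda\la t_2t_0\ra=\la t_0^3\ra-2\la u\,t_0^2\ra+z,\qquad
 \Lambda\la t_1^2\ra=\chi z-2\la u\,t_0^2\ra+z.
\]
Hence
\begin{equation}\label{eq:Lc}
 \Lambda c=(3s-\chi)z+3s\zeta.
\end{equation}
Finally, \eqref{eq:join} and \eqref{eq:euler} give
\[
 \Lambda\bar P
 =-2\sum_{|e_\mu|=3}\big(\tau_0(e_\mu e^\mu)-\tau_0(e_\mu)\tau_0(ue^\mu)\big)
 =2h^1z+2\zeta.
\]
Insert these four values into the conjugate of \eqref{eq:tau4}. The coefficient
of $\zeta$ is $6(s-2)-6s+12=0$. What remains is
\begin{align}
 \Lambda\big(\overline{\Lambda\tau_4(1)}\big)
 &=\big(18(s-2)-2(3s-\chi)+12h^1\big)z\notag\\
 &=(12s-36+2\chi+12h^1)\,z.\label{eq:second}
\end{align}
As $z\neq0$, comparing \eqref{eq:first} with \eqref{eq:second} gives
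$2\chi+12h^1=48$.
\end{proof}

\subsection{The odd part of the center}

\begin{Lem}\label{lem:inj}
The maps $\theta:A\to H$ and $\tau_1:A^1\to H^{1,0}$ are injective. Conjugation
takes $\theta(A^i)$ to $\theta(A^{4-i})$.
\end{Lem}

\begin{proof}
We know that $\theta(1)\neq0$. Let $a\neq0$ be homogeneous of positive degree,
and suppose that $\tau_0(a)=\tau_1(a)=0$. Choose $a'$ with $aa'=\omega$. Then
\eqref{eq:join} gives
\[
 z=\tau_0(au)\,\tau_0(a').
\]
If $|a|\geq2$, then $au=0$, by \eqref{eq:av} or for degree reasons. If $|a|=1$,
then $z$ is a product of two odd classes. In both cases $z^2=0$, which
contradicts Proposition \ref{prop:faithful}. As $\theta(A^i)$ lies in the part
of $H$ with $q-p=i-2$, this proves injectivity.

It follows that $\theta(A)$ is the smallest subspace $V\subseteq H$ with
$K\in V\otimes H$. Since $K$ is real, $\theta(A)$ is closed under conjugation.
Conjugation changes the sign of $q-p$, and the last claim follows.
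\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
By Section \ref{sec:surfaces} we may assume $n\geq2$. If $h^1=0$, then $h^2=22$
by Theorem \ref{thm:noether}. The product on $A$ is determined by a
nondegenerate quadratic form on $A^2$. So $A$ is the Hochschild cohomology
algebra of a K3 surface.

Now let $h^1>0$. By Lemmas \ref{lem:D} and \ref{lem:inj}, the operators
$D_\alpha$ and $\bar D_{\alpha'}$ preserve $\theta(A)\cong A$. On this space
the $D_\alpha$ anticommute with each other, and so do the $\bar D_{\alpha'}$.
By Lemma \ref{lem:commute},
\[
 D_\alpha\bar D_{\alpha'}+\bar D_{\alpha'}D_\alpha
 =i_{X_\alpha}(\bar\eta_{\alpha'})+\overline{i_{X_{\alpha'}}}(\eta_\alpha)
 =:\phi(\alpha,\alpha')
\]
is a scalar.

We claim that $\phi$ is nondegenerate. Given $\alpha\neq0$, write
$\overline{\theta(\alpha)}=\theta(\beta)$ with $0\neq\beta\in A^3$. Choose
$\alpha'$ with $\alpha'\beta=\omega$. The operator $\bar D_{\alpha'}$ lowers the
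degree in $A$, so it kills $\theta(1)$. Hence
\[
 \phi(\alpha,\alpha')\,\theta(1)=\bar D_{\alpha'}\theta(\alpha)
 =\overline{\theta(\omega)}\neq0.
\]

So $A$ is a module over the Clifford algebra of the hyperbolic space
$A^1\oplus\overline{A^1}$. Every such graded module is free over the exterior
algebra $\bigwedge A^1$. Therefore $\chi=0$. Theorem \ref{thm:noether} now gives
$h^1=4$ and $h^2=6$. Thus $\dim A=16$ and $A=\bigwedge A^1$. This is the
Hochschild cohomology algebra of an abelian surface.
\end{proof}

\subsection{The cohomology of the moduli space}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
Again we may assume $n\geq2$. In each of the two cases, the triple
$(A,\la\ \ra,v)$ is determined up to isomorphism by the number
$\la v^2\ra=2-2n$. In the first case this is Witt's theorem. In the second case
it holds because $SL_4$ acts transitively on the bivectors with a given nonzero
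Pfaffian. Call a quantity \emph{universal} if it depends only on this triple.

Let $f$ be a polynomial in the symbols $\tau_k(a)$, of bidegree $(2n,2n)$. We
claim that $\int_Mf$ is universal. The map
\[
 \Lambda^n:H^{2n,2n}\to H^{0,2n}
\]
is an isomorphism, because $\sigma$ is symplectic. By Proposition
\ref{prop:cutjoin}, the class $\Lambda^nf$ is given by a universal polynomial
in $z$ and the classes in $\tau_0(A^3)$. If $h^1=0$, it is therefore
$\varepsilon(f)z^n$ for a universal number $\varepsilon(f)$.

Let $h^1=4$. By Lemmas \ref{lem:K}(4) and \ref{lem:inj}, we have
$\tau_1:A^1\cong H^{1,0}$, and then also $\tau_0:A^3\cong H^{0,1}$. Let
$\beta_1,\dots,\beta_4\in H^{0,1}$ be the image of a basis of $A^3$. Put
$y=z+\zeta$, so that $\Lambda c=3sy$ by \eqref{eq:Lc}. We show that
$y^{n-1}=0$.

By Lemma \ref{lem:D}, every holomorphic vector field $X$ is of the form
$X_\alpha$. So $i_X\at$ is central. Since
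$c=\frac12\str((\operatorname{ad}\at)^2)$, it follows that $i_Xc=0$. As $c$ is
real, Lemma \ref{lem:commute} gives $\overline{i_X}(y)=0$.

The form $\int_M\xi\xi'\sigma^{n-1}\bar\sigma^n$ on $H^{1,0}$ is nondegenerate.
This is Serre duality between $H^{2n-1,0}=\sigma^{n-1}H^{1,0}$ and
$H^{1,2n}=\bar\sigma^nH^{1,0}$. It means that holomorphic vector fields and
holomorphic 1-forms pair perfectly. So we can choose four derivations
$\overline{i_X}$ dual to $\beta_1,\dots,\beta_4$. The class
$\beta_1\beta_2\beta_3\beta_4\,y^{n-1}$ vanishes for degree reasons. Applying
the four derivations to it gives $y^{n-1}=0$.

Now substitute $z=y-\zeta$ in the universal polynomial. The class $\zeta$ is a
universal quadratic expression in the $\beta_j$. Hence
\[
 \Lambda^nf=\varepsilon(f)\,\beta_1\beta_2\beta_3\beta_4\,y^{n-2}
\]
for a universal number $\varepsilon(f)$.

In both cases, $\int_Mf=C\varepsilon(f)$ for a constant $C$ that does not
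depend on $f$. By Lemma \ref{lem:K}(3), the top Chern class that belongs to
$-\theta(v)$ has integral $1$. It is a universal polynomial, so $C$ is
universal. This proves the claim.

By Lemma \ref{lem:K}(4) and Poincar\'e duality, $H$ is the algebra of
polynomials in the symbols $\tau_k(a)$ modulo the kernel of the pairing
$\int_Mff'$. So the bigraded algebra $H$ and its integral are universal. By
Lemma \ref{lem:K}(2), so are the Chern classes. It remains to compare with the
examples of Section \ref{sec:sheaves}.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Stability conditions}

Let $\mP$ be a numerical Bridgeland stability condition on a CY2 category
$\mC$. We say that $\mP$ \emph{has proper moduli spaces} if the following holds
for each phase and each numerical class $\nu$. The semistable objects form an
open substack $\mathfrak M(\nu)$ of finite type in the stack of objects, and
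this substack has a proper good moduli space. This is known for the usual
stability conditions on K3 surfaces, on abelian surfaces, and on the Kuznetsov
components of cubic fourfolds \cite{AHLH,BLMNPS}.

\begin{Prop}\label{prop:stab}
Suppose that $\mP$ has proper moduli spaces and uncountably many stable
objects. Then $\mC$ has a compact moduli space.
\end{Prop}

\begin{proof}
A rigid stable object is an open point of one of countably many stacks of
finite type. So there is a stable object $E$ with $\Ext^1(E,E)\neq0$. Let
$\varphi$ be its phase and $\nu$ its class. The Euler form satisfies
$\chi(\nu,\nu)\leq0$.

Since $\mathfrak M(\nu)$ has finite type, only finitely many classes occur as
subobjects in $\mP(\varphi)$ of its objects. Choose $F\in\mC$ such that
$\vartheta=\chi(F,-)$ vanishes on $\nu$, but on none of these classes that is
not proportional to $\nu$. Consider $\vartheta$-stability in $\mP(\varphi)$, in
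the sense of King \cite{Ki}. The object $E$ is $\vartheta$-stable. Every stable
factor of a $\vartheta$-semistable object of class $\nu$ has class a positive
multiple of $\nu$. Let $\nu_0$ be the smallest multiple that occurs.

Every $\vartheta$-semistable object of class $\nu_0$ is $\vartheta$-stable.
Otherwise, we could put it in the place of a factor of class $\nu_0$ in a
polystable object of class $\nu$, and obtain a smaller factor.

These objects form the semistable locus in $\mathfrak M(\nu_0)$ of the line
bundle $\det\sHom(F,-)$ or its dual, relative to the good moduli space. This is
the Hilbert--Mumford criterion, which applies \'etale locally on the good
moduli space by \cite{AHR}. So this locus has a good moduli space $M$ that is
projective over the one of $\mathfrak M(\nu_0)$. In particular, $M$ is proper.

All objects in the locus are $\vartheta$-stable. Hence it is a
$\mathbb G_m$-gerbe over $M$, and both conditions of Definition
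\ref{def:moduli} hold. The unit and the trace locally split off the terms of
$\mA$ in degrees $0$ and $2$. So $\Omega^1_M$ is locally free, and $M$ is
smooth of dimension $2-\chi(\nu_0,\nu_0)\geq2$. The gerbe is then torsion, and
any connected component of $M$ will do.
\end{proof}

\begin{Thm}\label{thm:geometric}
Let $\mC$ be an indecomposable CY2 category that is admissible in $D^b(X)$ for
a smooth projective variety $X$. Suppose that $\mC$ carries a stability
condition with proper moduli spaces. Then $\HH^\bullet(\mC)$ is the Hochschild
cohomology algebra of a K3 surface or of an abelian surface.
\end{Thm}

\begin{proof}
The stable objects generate $K_0(\mC)$. So it suffices to show that $K_0(\mC)$
is uncountable. We use the argument of Bloch and Srinivas \cite{BS}.

Suppose that countably many objects $E_j$ generate $K_0(\mC)$. Choose a
countable algebraically closed field $k\subset\CC$ over which $X$, the $E_j$ and
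the kernel of the projection $\pi$ onto $\mC$ are defined. For a $k$-variety
$V$, let $\pi$ act on $G_0(V\times X)$ through the second factor. We claim that
$\pi G_0(V\times X)_\QQ$ is spanned by external products with the $E_j$.

This holds over each generic point of $V$. Indeed, its residue field embeds in
$\CC$ over $k$, and field extensions are injective on rational $K_0$. The claim
follows from the localization sequence, by induction on $\dim V$.

Now take $V=X$ and apply the claim to the kernel of $\pi$. We find that the
image of $\pi$ on $H^\bullet(X,\CC)$ is spanned by algebraic classes. But this
image is the Hochschild homology of $\mC$, and
$\HH_2(\mC)\cong\HH^0(\mC)$ is not zero. This is a contradiction.
\end{proof}

\subsection{Inner products of symplectic 2-representations}

Let $S$ be a projective K3 surface or an abelian surface. Let $\varrho$ be a
2-representation of a finite group $G$ on $\mV=D^b(S)$. We make three
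assumptions.
\begin{enumerate}
\item It is \emph{faithful}: $\varrho(g)$ is not isomorphic to the identity for
 $g\neq1$.
\item It is \emph{symplectic}: $G$ acts trivially on $H^{2,0}(S)$.
\item It fixes a stability condition in Bridgeland's distinguished component
 \cite{Br}.
\end{enumerate}
Beckmann and Oberdieck \cite{BO} give a criterion for $\mV^G$ to be the twisted
derived category of a surface. The next result determines the center of $\mV^G$
in all cases.

\begin{Thm}\label{thm:orbifold}
The algebra $\HH^\bullet(\mV^G)$ is the Hochschild cohomology of a K3 surface
or of an abelian surface. For every 2-cocycle $\psi:G\times G\to\CC^*$ we have
\[
 \frac1{|G|}\sum_{gh=hg}\chi_\varrho(g,h)\,\frac{\psi(h,g)}{\psi(g,h)}
 \ \in\ \{0,24\}.
\]
\end{Thm}

\begin{proof}
The category $\mV^G$ is smooth and proper \cite{BP}. The trace of $\mV$ is
$G$-invariant, so it makes $\mV^G$ a CY2 category.

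Consider Ganter's twisted group algebra $R=\bigoplus R_g$, where
$R_g=\mathbb Tr^0(\varrho(g))$. We have $R_1=\CC$. For $g\neq1$, faithfulness
gives $R_gR_{g^{-1}}=0$. So $\bigoplus_{g\neq1}R_g$ is an ideal. It is
nilpotent, because any word of length $|G|$ in $G$ has a nonempty consecutive
subword with product $1$. By \eqref{eq:ganter}, the ring
$\HH^0(\mV^G)=R^G$ is local. Thus $\mV^G$ is indecomposable.

The fixed stability condition induces one on $\mV^G$, which has proper moduli
spaces by \cite{BO}. Each stable object $E$ of $\mV$ is a summand of the
semistable equivariant object $\bigoplus_g\varrho(g)E$. So it is a
Jordan--H\"older factor of some stable object of $\mV^G$. Since $\mV$ has
uncountably many stable objects, so does $\mV^G$. The first claim now follows
from Proposition \ref{prop:stab} and Theorem \ref{thm:center}.

For the second claim, tensor $\varrho$ with the one-dimensional
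2-representation defined by $\psi$. This preserves our three assumptions. By
\cite{Ga}, it multiplies the 2-character by $\psi(h,g)/\psi(g,h)$. Now apply
\eqref{eq:inner}.
\end{proof}

\subsection{Mukai's formula}

Keep the above assumptions, with $S$ a K3 surface and $G$ cyclic of order $N$,
generated by $g$. For $d\mid N$, let $G_d$ be the subgroup of order $d$. By
Theorem \ref{thm:orbifold}, we have $\chi(\mV^{G_d})=24\,\delta_d$ with
$\delta_d\in\{0,1\}$. Let $J(d)=d^2\prod_{p\mid d}(1-p^{-2})$ be the number of
generating pairs of $G_d$.

\begin{Cor}
The trace of $g$ on $H^\bullet(S,\QQ)$ is
\[
 \frac{24}{J(N)}\sum_{d\mid N}\mu(N/d)\,d\,\delta_d,
\]
where $\mu$ is the M\"obius function. In particular, for $N=p$ prime it is
$24/(p+1)$ or $-24/(p^2-1)$.
\end{Cor}

\begin{proof}
The 2-character is invariant under $SL_2(\mathbb Z)$, by \cite{BZN}. This group
permutes the generating pairs of $G_d$ transitively. So $\chi_\varrho$ takes a
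single value $r_d$ on them, and $r_N=\chi_\varrho(1,g)$ is the trace in
question. For $m\mid N$, formula \eqref{eq:inner} becomes
\[
 \sum_{d\mid m}J(d)\,r_d=24\,m\,\delta_m.
\]
M\"obius inversion finishes the proof.
\end{proof}

If all $\delta_d$ equal $1$, the trace is
$24\big/\big(N\prod_{p\mid N}(1+1/p)\big)$. This is Mukai's formula for
symplectic automorphisms, the starting point of his comparison with the Mathieu
group \cite{Mu2}.

\appendix
\section{The class of the diagonal}

The results of this appendix are due to Markman \cite{Ma} for sheaves on
symplectic surfaces. We include the argument to make clear that it needs
neither a surface nor a projective moduli space. Let $M$ be a compact moduli
space of dimension $2n\geq2$, and let $\mE=\sHom(p_2^*\EE,p_1^*\EE)$.

\begin{Lem}\label{lem:local}
Away from $\Delta$, the complex $\mE[1]$ is a vector bundle of rank $2n-2$. Near
a point of $\Delta$, the complex $\mE$ has the form
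\[
 \mO\xrightarrow{\ d_0\ }\mO^{2n}\xrightarrow{\ d_1\ }\mO,
\]
in degrees $0,1,2$. The entries of $d_0$ generate the ideal of $\Delta$, and so
do the entries of $d_1$.
\end{Lem}

\begin{proof}
The first claim follows from Definition \ref{def:moduli} and Serre duality. For
the second, take a minimal model at the given point. The differentials vanish
along $\Delta$, since the fibrewise cohomology has constant dimension there.
Their derivatives in a normal direction are given by composition with the
Kodaira--Spencer class of that direction. So they are given by the maps
\[
 T_xM\to\Hom(\Ext^0,\Ext^1)\quad\text{and}\quad T_xM\to\Hom(\Ext^1,\Ext^2),
\]
where $\Ext^i=\Ext^i(E_x,E_x)$. Both are isomorphisms, the second by Serre
duality.
\end{proof}

\begin{Lem}\label{lem:markman}
Let $m\in H^2(M\times M,\CC)$ be arbitrary. The Chern classes that belong to
the Chern character $-\ch(\mE)\exp(m)$ satisfy $c_{2n-1}=0$ and
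$c_{2n}=[\Delta]$.
\end{Lem}

\begin{proof}
For a class of rank $r$, twisting by $\exp(m)$ fixes $c_{r+1}$ and replaces
$c_{r+2}$ by $c_{r+2}-mc_{r+1}$. Here $r=2n-2$, so we may assume $m=0$.

Let $\rho$ be the blow-up of $\Delta$, and let $j$ be the inclusion of the
exceptional divisor $D$. By Lemma \ref{lem:local}, each differential of
$\rho^*\mE$ is locally an equation of $D$ times a nowhere vanishing map.
Moreover, the outer cohomology sheaves of $\mE|_\Delta=\mA$ are trivial line
bundles. Hence $\rho^*\mE$ has cohomology $\mO_D$ in degree two. In degree one,
its cohomology is an extension of a vector bundle $W$ of rank $2n-2$ by
$\mO_D(D)$. Therefore
\[
 \rho^*c(-\mE)=c(W)(1-D^2).
\]
Put $h=-D|_D$. This is the hyperplane class on the fibres $\mathbb P^{2n-1}$ of
$D\to\Delta$. For $i>2n-2$ we get
\[
 c_i(-\mE)=\rho_*j_*\big(h\,c_{i-2}(W)\big).
\]
For $i=2n-1$ this vanishes, since the class in brackets has smaller degree than
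the fibres. On a fibre, $\rho^*c(-\mE)$ restricts to $1$, so $c(W)$ restricts to
$(1-h^2)^{-1}$. Thus $h\,c_{2n-2}(W)$ has integral $1$ over the fibres, and
$c_{2n}(-\mE)=[\Delta]$.
\end{proof}

\begin{thebibliography}{BLMNPS}

\bibitem[AHR]{AHR} J. Alper, J. Hall and D. Rydh, A Luna \'etale slice theorem
for algebraic stacks, \emph{Ann. of Math.} 191 (2020).

\bibitem[AHLH]{AHLH} J. Alper, D. Halpern-Leistner and J. Heinloth, Existence
of moduli spaces for algebraic stacks, \emph{Invent. Math.} 234 (2023).

\bibitem[BN]{BN} D. Bar-Natan, On the Vassiliev knot invariants,
\emph{Topology} 34 (1995).

\bibitem[BLMNPS]{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and
P. Stellari, Stability conditions in families, \emph{Publ. Math. IH\'ES} 133
(2021).

\bibitem[BP]{BP} A. Bayer and A. Perry, Kuznetsov's Fano threefold conjecture
via K3 categories and enhanced group actions, \emph{J. Reine Angew. Math.} 800
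(2023).

\bibitem[BO]{BO} T. Beckmann and G. Oberdieck, Equivariant categories of
symplectic surfaces and fixed loci of Bridgeland moduli spaces,
\emph{Algebr. Geom.} 9 (2022).

\bibitem[BZN]{BZN} D. Ben-Zvi and D. Nadler, Secondary traces,
arXiv:1305.7177.

\bibitem[BS]{BS} S. Bloch and V. Srinivas, Remarks on correspondences and
algebraic cycles, \emph{Amer. J. Math.} 105 (1983).

\bibitem[Br]{Br} T. Bridgeland, Stability conditions on K3 surfaces,
\emph{Duke Math. J.} 141 (2008).

\bibitem[CW]{CW} A. C\u{a}ld\u{a}raru and S. Willerton, The Mukai pairing I: a
categorical approach, \emph{New York J. Math.} 16 (2010).

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, Real
homotopy theory of K\"ahler manifolds, \emph{Invent. Math.} 29 (1975).

\bibitem[GV]{GV} M. Gaberdiel and R. Volpato, Mathieu Moonshine and orbifold
K3s, arXiv:1206.5143.

\bibitem[Ga]{Ga} N. Ganter, Inner products of 2-representations,
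\emph{Adv. Math.} 285 (2015).

\bibitem[GK]{GK} N. Ganter and M. Kapranov, Representation and character theory
in 2-categories, \emph{Adv. Math.} 217 (2008).

\bibitem[GGRT]{GGRT} P. Goddard, J. Goldstone, C. Rebbi and C. Thorn, Quantum
dynamics of a massless relativistic string, \emph{Nuclear Phys. B} 56 (1973).

\bibitem[HH]{HH} F. Hirzebruch and T. H\"ofer, On the Euler number of an
orbifold, \emph{Math. Ann.} 286 (1990).

\bibitem[Ka]{Ka} M. Kapranov, Rozansky--Witten invariants via Atiyah classes,
\emph{Compositio Math.} 115 (1999).

\bibitem[Ki]{Ki} A. King, Moduli of representations of finite-dimensional
algebras, \emph{Quart. J. Math.} 45 (1994).

\bibitem[Ku]{Ku} A. Kuznetsov, Calabi--Yau and fractional Calabi--Yau
categories, \emph{J. Reine Angew. Math.} 753 (2019).

\bibitem[KM]{KM} A. Kuznetsov and D. Markushevich, Symplectic structures on
moduli spaces of sheaves via the Atiyah class, \emph{J. Geom. Phys.} 59 (2009).

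\bibitem[MS]{MS} E. Macr\`i and P. Stellari, Lectures on non-commutative K3
surfaces, Bridgeland stability, and moduli spaces, in \emph{Birational Geometry
of Hypersurfaces}, Springer, 2019.

\bibitem[Ma]{Ma} E. Markman, Generators of the cohomology ring of moduli spaces
of sheaves on symplectic surfaces, \emph{J. Reine Angew. Math.} 544 (2002).

\bibitem[Mu1]{Mu1} S. Mukai, Symplectic structure of the moduli space of
sheaves on an abelian or K3 surface, \emph{Invent. Math.} 77 (1984).

\bibitem[Mu2]{Mu2} S. Mukai, Finite groups of automorphisms of K3 surfaces and
the Mathieu group, \emph{Invent. Math.} 94 (1988).

\bibitem[Ob]{Ob} G. Oberdieck, Universality of descendent integrals over moduli
spaces of stable sheaves on K3 surfaces, \emph{\'Epijournal G\'eom.
Alg\'ebrique} 6 (2022).

\bibitem[Pe1]{Pe1} A. Perry, Hochschild cohomology and group actions,
\emph{Math. Z.} 297 (2021).

\bibitem[Pe2]{Pe2} A. Perry, The integral Hodge conjecture for two-dimensional
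Calabi--Yau categories, \emph{Compos. Math.} 158 (2022).

\bibitem[PPZ]{PPZ} A. Perry, L. Pertusi and X. Zhao, Stability conditions and
moduli spaces for Kuznetsov components of Gushel--Mukai varieties,
\emph{Geom. Topol.} 26 (2022).

\bibitem[Ve]{Ve} M. Verbitsky, Action of the Lie algebra of $SO(5)$ on the
cohomology of a hyperk\"ahler manifold, \emph{Funct. Anal. Appl.} 24 (1990).

\end{thebibliography}
\end{document}
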